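\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\calH}{\mathcal H}
\newcommand{\calD}{\mathcal D}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\AM}{\operatorname{AM}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\vp}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}

\title{Sharp convergence of the K\"ahler--Ricci iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a K\"ahler--Einstein Fano manifold the Ricci iteration is known to converge after pulling back by a sequence of automorphisms. We show that the automorphisms are not needed and find the optimal exponential rate. The same holds in any K\"ahler class with a metric of constant scalar curvature. In the Fano case the estimates do not depend on the time step, and the iteration approximates the K\"ahler--Ricci flow to first order, uniformly for all time. This proves the conjectured scaling limit. On a K-semistable Fano manifold the iteration converges to the K-polystable degeneration.
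\end{abstract}

\section{Introduction}

Rubinstein \cite{R07,R08} proposed to construct Einstein metrics of positive curvature on a compact manifold $M$ by solving the equations
\begin{equation}\label{RI}
\Ric g_k=g_{k-1},\qquad k\ge1,
\end{equation}
one after another. The resulting sequence, called a Ricci iteration, plays the role of the Ricci flow in discrete time.

The theory is most developed for K\"ahler metrics. If $M$ is Fano and $g_0$ is a K\"ahler metric in the class $c_1(M)$, then Yau's theorem produces a unique sequence of K\"ahler metrics solving \eqref{RI}. Suppose that $M$ carries a K\"ahler--Einstein metric. When there are no holomorphic vector fields, Berman et al.\ \cite{BBEGZ}, extending \cite{R08}, proved that $g_k$ converges smoothly. In general, Darvas and Rubinstein \cite{DR} found automorphisms $h_k$ such that $h_k^*g_k$ converges smoothly, which settled \cite[Conjecture 3.2]{R08}. K.~Zhang \cite{Zh} then extended their theorem to constant scalar curvature K\"ahler (cscK) metrics in an arbitrary class.

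The last two results are proved by compactness. They leave open whether $g_k$ converges or keeps drifting along the noncompact family of K\"ahler--Einstein metrics. They give no rate, and their estimates are not uniform when the time step of the iteration tends to zero. We address these three points, beginning with the first two.

We write $c_1(M)$ for the class of the Ricci form, and $\Delta_\om=\tr_\om\ddbar$ for one half of the Riemannian Laplacian. All $C^m$ norms are taken with respect to the initial metric.

\begin{theorem}\label{ThmA}
Let $M$ be a Fano manifold with a K\"ahler--Einstein metric in $c_1(M)$, and let $\nu$ be the smallest eigenvalue of $-\Delta$ for this metric that is greater than $1$. For every K\"ahler metric $g_0$ in $c_1(M)$, the sequence \eqref{RI} converges smoothly to a K\"ahler--Einstein metric $g_\infty$, and
\[
\|g_k-g_\infty\|_{C^m}\le C_m\nu^{-k}\qquad\text{for all }k,m\ge0.
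\]
There are initial metrics for which $\|g_k-g_\infty\|_{C^0}\ge c\,\nu^{-k}$ with $c>0$.
\end{theorem}

\subsection{The two-sphere}

On the unit sphere the eigenvalues of $-\Delta$ are $l(l+1)/2$, so $\nu=3$. Thus the uniformization procedure of \cite[\S1.1]{DR} needs no M\"obius transformations.

\begin{corollary}
Let $g_0$ be a metric of area $4\pi$ on $S^2$, with Gauss curvature $K_0$ and Laplace--Beltrami operator $\Delta_0$. Put $u_0=0$ and solve
\[
\Delta_0u_k=2K_0-2e^{u_{k-1}},\qquad \int_{S^2}e^{u_k}dA_{g_0}=4\pi .
\]
Then $u_k=u_\infty+O(3^{-k})$ in every $C^m$, and $e^{u_\infty}g_0$ has curvature $1$.
\end{corollary}

\subsection{The limit of small time steps}

For $\om_0\in c_1(M)$, the K\"ahler--Ricci flow $\om(t)$ solves $\dot\om=-\Ric\om+\om$, $\om(0)=\om_0$. It exists for all time \cite{Cao}. Its backward Euler scheme
\begin{equation}\label{RItau}
\frac{\om^\tau_k-\om^\tau_{k-1}}{\tau}=-\Ric\om^\tau_k+\om^\tau_k,\qquad \om_0^\tau=\om_0,
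\end{equation}
is the time $\tau$ Ricci iteration of \cite{R08}. It is defined on every Fano manifold when $\tau\le1$, and it reduces to \eqref{RI} when $\tau=1$. Darvas and Rubinstein close \cite{DR} by asking for estimates that survive as $\tau\to0$. The expected limit is stated there, and is recorded as open in \cite[\S1]{Zh}.

\begin{conj}\label{Conj}
As $\tau\to0$, the iteration \eqref{RItau} converges to the K\"ahler--Ricci flow.
\end{conj}

For a different scheme, the Bergman iteration, such a limit was obtained by Berman \cite{Be13}. We prove Conjecture \ref{Conj} together with the uniform estimates.

\begin{theorem}\label{ThmB}
Let $M$ be a Fano manifold and $\om_0\in c_1(M)$ a K\"ahler form.

(i) For all $T,m$ there are $C,\tau_0>0$ such that $\|\om_k^\tau-\om(k\tau)\|_{C^m}\le C\tau$ whenever $\tau\le\tau_0$ and $k\tau\le T$.

(ii) Suppose $M$ admits a K\"ahler--Einstein metric, and put $\lambda=\nu-1$. Then $\om_k^\tau$ converges to a K\"ahler--Einstein form $\om_\infty^\tau$. For every $m$ there is $C=C(\om_0,m)$ such that, for all $\tau\in(0,1]$ and all $k\ge0$,
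\begin{align}
\|\om_k^\tau-\om_\infty^\tau\|_{C^m}&\le C(1+\tau\lambda)^{-k},\label{rate}\\
\|\om_k^\tau-\om(k\tau)\|_{C^m}&\le C\tau.\label{error}
\end{align}
Unless $\om_0$ has constant scalar curvature, the order in \eqref{error} is exact:
\begin{equation}\label{exact}
\liminf_{\tau\to0}\ \tau^{-1}\sup_k\|\om_k^\tau-\om(k\tau)\|_{C^0}>0 .
\end{equation}
\end{theorem}

In particular, the K\"ahler--Einstein metric selected by the iteration lies within $O(\tau)$ of the one selected by the flow.

\subsection{Arbitrary K\"ahler classes}

Let $M$ be a compact connected K\"ahler manifold of dimension $n$, and let $\calH$ be the space of K\"ahler forms in a fixed class, with the $C^\infty$ topology. For $\eta\in\calH$ let $R_\eta=\tr_\eta\Ric\eta$, let $\bar R$ be its average, and define $f_\eta$ up to a constant by $\Delta_\eta f_\eta=R_\eta-\bar R$. The general form of the iteration \cite{R07,R08} is
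\begin{equation}\label{RIgen}
\frac{\om^\tau_k-\om^\tau_{k-1}}{\tau}=-\ddbar f_{\om_k^\tau},\qquad \om_0^\tau=\om_0\in\calH .
\end{equation}
It discretizes the pseudo-Calabi flow $\dot\om=-\ddbar f_\om$, which has a unique smooth solution on a maximal interval $[0,T_{\max})$ \cite{CZ}. In the class $c_1(M)$ these are \eqref{RItau} and the K\"ahler--Ricci flow.

Suppose $\om\in\calH$ is cscK, and put $\calD u=\bar\partial\nabla^{1,0}u$. Let $\lambda$ be the smallest positive number for which
\[
\calD^*\calD u=-\lambda\Delta_\om u
\]
has a nonconstant solution. Any two cscK forms in $\calH$ differ by an automorphism \cite{BB}, so $\lambda$ depends only on the class. If $\Ric\om=\om$, then $\calD^*\calD=\Delta^2+\Delta$ and $\lambda=\nu-1$. Hence Theorem \ref{ThmA} is a special case of the next result.

\begin{theorem}\label{ThmC}
Suppose $\calH$ contains a cscK form, and let $\tau>0$. For every $\om_0\in\calH$ the iteration \eqref{RIgen} converges smoothly to a cscK form $\om_\infty^\tau$, and \eqref{rate} holds with $C=C(\om_0,m,\tau)$. For some $\om_0$ one has $\|\om_k^\tau-\om_\infty^\tau\|_{C^0}\ge c(1+\tau\lambda)^{-k}$ with $c>0$.
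\end{theorem}

The dependence on $\tau$ is governed by the flow.

\begin{theorem}\label{ThmD}
Let $\om(t)$ be the pseudo-Calabi flow starting at $\om_0\in\calH$. The conclusion of Theorem \ref{ThmB}(i) holds for every $T<T_{\max}$. Moreover, the following are equivalent.

(a) $T_{\max}=\infty$, and $\om(t_j)$ converges smoothly to a cscK form for some sequence $t_j\to\infty$.

(b) The forms $\om_k^\tau$ are defined for all $k\ge0$ and $\tau\in(0,1]$, and lie in a compact subset of $\calH$.

\noindent When these hold, so do \eqref{rate} and \eqref{error}, with $C$ independent of $\tau\in(0,1]$, and so does \eqref{exact} unless $\om_0$ is cscK.
\end{theorem}

On a Fano manifold with a K\"ahler--Einstein metric, the K\"ahler--Ricci flow converges smoothly to such a metric from any initial form in $c_1(M)$. This is the theorem of Perelman and Tian--Zhu \cite{TZ}; see also \cite[Theorem 1]{GPS}. So (a) holds, and Theorem \ref{ThmB} follows from Theorem \ref{ThmD}. By \cite{Cao}, (a) also holds in the class $-c_1(M)$ when $c_1(M)<0$, and in every class when $c_1(M)=0$.

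The main step in both theorems is a stability estimate near the family of cscK metrics that is uniform in $\tau$. Its splitting into tangential and normal directions follows the generalized principle of linearized stability for parabolic equations \cite{PSZ}. Exponential stability of the pseudo-Calabi flow itself is due to Chen and Zheng \cite{CZ}. The comparison with the flow on bounded intervals uses the consistency and stability method of numerical analysis; compare \cite{GOPT}.

\subsection{Fano manifolds without K\"ahler--Einstein metrics}

A K-semistable Fano manifold $M$ has a special degeneration to a K-polystable $\mathbb Q$-Fano variety $M_\infty$, which is unique \cite{LWX}. The K\"ahler--Ricci flow finds this variety \cite{CSW,LWX}. We show that the iteration does too.

\begin{theorem}\label{ThmE}
Let $M$ be a Fano manifold, $\om_0\in c_1(M)$ a K\"ahler form, and $\tau\in(0,1]$. Write $\om_k=\om_k^\tau$.

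(i) If $M$ is K-semistable, then $\int_M|\Ric\om_k-\om_k|_{\om_k}\om_k^n\to0$. Moreover, $(M,\om_k)$ converges in the Gromov--Hausdorff sense to the metric completion of the regular part of $M_\infty$ with its K\"ahler--Einstein metric.

(ii) Otherwise, these integrals are bounded below by a positive constant.
\end{theorem}

The proof shows that the iterates are almost K\"ahler--Einstein in the sense of Tian and Wang \cite{TW}, who proved the same for Aubin's continuity path.

\section{The iteration on the level of potentials}\label{SecPot}

Fix a reference form $\om\in\calH$. Functions are real valued and, until \S\ref{SecGH}, are taken modulo constants. Put $\om_\vp=\om+\ddbar\vp$ and $\Delta_\vp=\Delta_{\om_\vp}$, and let $\calH_\om$ be the set of smooth $\vp$ with $\om_\vp>0$. Define
\[
N(\vp):=-f_{\om_\vp}=\log\frac{\om_\vp^n}{\om^n}-P(\vp),\qquad\text{where}\quad \Delta_\vp P(\vp)=\tr_{\om_\vp}\Ric\om-\bar R .
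\]
The flow becomes $\dot\psi=N(\psi)$, and the iteration becomes
\begin{equation}\label{RIpot}
\vp_k-\tau N(\vp_k)=\vp_{k-1}.
\end{equation}
We often omit the superscript $\tau$. Equation \eqref{RIgen} is equivalent to its trace,
\begin{equation}\label{twisted}
R_{\om_k}-\tau^{-1}\tr_{\om_k}\om_{k-1}=\bar R-n/\tau .
\end{equation}
This is a twisted cscK equation with a positive twisting form, so it has at most one solution $\om_k\in\calH$ \cite[Theorem 4.5]{BB}. In particular, the iteration commutes with automorphisms that preserve the class.

Let $H^r$ be the $L^2$ Sobolev space modulo constants, with inner product $\langle u,v\rangle_r=\int_Mu(-\Delta_\om)^rv\,\om^n$ and norm $\|\cdot\|_r$. Throughout, $s\ge n+4$ is an integer, so that $H^s\subset C^3$. Note that $|\langle u,v\rangle_s|\le\|u\|_{s-1}\|v\|_{s+1}$. Write $L_\psi$ for the derivative of $N$ at $\psi$, and
\[
Q_\psi(w)=N(\psi+w)-N(\psi)-L_\psi w .
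\]

\begin{lemma}\label{LemEst}
Let $K\subset\calH_\om$ be compact. There are $c,\delta,C>0$, depending on $K$ and $s$, such that for $\psi\in K$, $\|w\|_s\le\delta$, $\|w'\|_s\le\delta$ and smooth $v$,
\begin{align}
\|Q_\psi(w)-Q_\psi(w')\|_{s-2}&\le C(\|w\|_s+\|w'\|_s)\|w-w'\|_s,\label{lip}\\
\|Q_\psi(w)\|_{s-1}&\le C\|w\|_s\|w\|_{s+1},\label{tame}\\
\|(L_\psi-L_0)v\|_{r-2}&\le C\|\psi\|_r\|v\|_r,\qquad r=s,\ s+1,\label{vary}\\
\langle L_\psi v,v\rangle_s&\le-c\|v\|_{s+1}^2+C\|v\|_s^2.\label{garding}
\end{align}
\end{lemma}

\begin{proof}
The equation for $P=P(\vp)$ can be written as
\[
\ddbar P\wedge\om_\vp^{n-1}=\Ric\om\wedge\om_\vp^{n-1}-\tfrac{\bar R}{n}\,\om_\vp^n .
\]
Let $r\ge n+4$ and $\vp\in H^r$ with $\om_\vp>0$. By elliptic theory, the left side defines an isomorphism from $H^r$ onto the space of top degree forms of class $H^{r-2}$ with zero integral. This isomorphism and the right side depend polynomially on $\vp$. Therefore $P$ is a smooth map into $H^r$, and $N$ is a smooth map into $H^{r-2}$, on the open set $\{\om_\vp>0\}\subset H^r$. Their second derivatives are bounded near any compact subset. This gives \eqref{lip}. It also gives \eqref{vary}, since the segments from $0$ to the points of $K$ form a compact subset of $\calH_\om$.

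The contribution of $P$ to $Q_\psi(w)$ has $H^s$ norm at most $C\|w\|_s^2$. The other contribution is $\Phi(\xi)=\log\det(1+\xi)-\tr\xi$, where $\xi$ is the endomorphism $\om_\psi^{-1}\ddbar w$. As $\Phi$ vanishes to second order at $0$, Moser's product and composition estimates \cite[Chapter 13, \S3]{Ta} give $\|\Phi(\xi)\|_{H^{s-1}}\le C\|\xi\|_{L^\infty}\|\xi\|_{H^{s-1}}$. This proves \eqref{tame}.

Finally, differentiating the equation for $P$ gives
\begin{equation}\label{Lformula}
L_\psi=\Delta_\psi-B_\psi,\qquad \Delta_\psi(B_\psi v)=\big\langle\ddbar v,\ \ddbar P(\psi)-\Ric\om\big\rangle_{\om_\psi}.
\end{equation}
So $B_\psi$ is bounded on $H^r$ for each $r\ge2$, uniformly for $\psi\in K$. Now \eqref{garding} follows from G\aa rding's inequality for $(-\Delta_\om)^s(-\Delta_\psi)$.
\end{proof}

Suppose for a moment that $\om$ is cscK. The derivative of the scalar curvature at $\om$ is the real operator $-\calD^*\calD$, so
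\[
A:=-L_0=(-\Delta_\om)^{-1}\calD^*\calD,\qquad \langle Av,v\rangle_1=\int_M|\calD v|^2\om^n .
\]
Thus $A$ is symmetric and nonnegative for $\langle\cdot,\cdot\rangle_1$. By ellipticity of $\calD^*\calD-\Delta_\om$, the map $1+A:H^{r+2}\to H^r$ is an isomorphism for $r\ge1$, and $\langle(1+A)v,v\rangle_1$ is comparable to $\|v\|_2^2$. Hence $A$ has discrete spectrum, with smallest positive eigenvalue $\lambda$, and the inner products
\[
(u,v)_r:=\langle(1+A)^{r-1}u,v\rangle_1
\]
define norms $|\cdot|_r$ equivalent to $\|\cdot\|_r$. They satisfy
\begin{equation}\label{adapted}
|(u,v)_s|\le|u|_{s-1}|v|_{s+1},\qquad |v|_{s+1}^2=|v|_s^2+(Av,v)_s .
\end{equation}

The next proposition locates one step of the iteration, with constants that do not depend on $\tau$.

\begin{prop}\label{PropStep}
Assume one of the following.

(i) $\psi$ lies in a compact set $K\subset\calH_\om$, and $\tau\le\tau_0$, where $\tau_0=\tau_0(K,s)$ is small.

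(ii) $\om$ is cscK, $\psi=0$, and $\tau\le\bar\tau$, where $\bar\tau>0$ is arbitrary.

\noindent Then there are $\delta,C>0$, independent of $\tau$ and $\psi$, with this property. If $\vp_{k-1}\in\calH_\om$ and $h:=\vp_{k-1}-\psi+\tau N(\psi)$ satisfies $\|h\|_s\le\delta$, then $\vp_k$ exists and $\|\vp_k-\psi\|_s\le C\|h\|_s$.
\end{prop}

\begin{proof}
We claim that $S=(1-\tau L_\psi)^{-1}$ exists and satisfies
\begin{equation}\label{resolvent}
\|Sv\|_s\le C_0\|v\|_s,\qquad \tau\|Sv\|_s\le C_0\|v\|_{s-2}.
\end{equation}
In case (ii) this follows from the spectral theorem for $A$, because $\tau(1+x)/(1+\tau x)\le\max(1,\bar\tau)$ for $x\ge0$. In case (i), the spectral theorem for $\Delta_\psi$ gives the same bounds for $S_0=(1-\tau\Delta_\psi)^{-1}$, since the Sobolev norms of the metrics $\om_\psi$, $\psi\in K$, are uniformly equivalent. By \eqref{Lformula}, $S=(1+\tau S_0B_\psi)^{-1}S_0$, and the first factor is uniformly bounded on $H^s$ when $\tau$ is small.

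For $\vp_k=\psi+w$, equation \eqref{RIpot} reads $w=Sh+\tau SQ_\psi(w)$. By \eqref{lip} and \eqref{resolvent}, if $\delta$ is small the right side is a contraction of the ball $\|w\|_s\le2C_0\|h\|_s$. Its fixed point gives $\vp=\psi+w\in H^s$ with $\om_\vp>0$ and
\[
\log(\om_\vp^n/\om^n)=P(\vp)+(\vp-\vp_{k-1})/\tau .
\]
If $\vp\in H^r$ with $r\ge s$, the right side is in $H^r$, so $\vp\in H^{r+2}$ by elliptic regularity. Hence $\vp$ is smooth, and by uniqueness it is $\vp_k$.
\end{proof}

\begin{lemma}\label{LemCont}
If the iteration is defined for all $\tau>0$, then for each $k$ the map $\tau\mapsto\om_k^\tau\in\calH$ is continuous.
\end{lemma}

\begin{proof}
Put $\alpha=\om_{k-1}/\tau$. At a solution, the linearization of \eqref{twisted} in the potential of $\om_k$ is a self-adjoint elliptic operator with quadratic form $-\int_M(|\calD v|^2+|\nabla^{1,0}v|_\alpha^2)\,\om_k^n$; see \cite[\S2]{Ha}. It is therefore invertible modulo constants. Apply the implicit function theorem in each $H^r$. The solutions it gives are smooth, as above, so by uniqueness they are the iterates. Now induct on $k$.
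\end{proof}

\section{Convergence without automorphisms}

In this section the reference form $\om$ is cscK. For $u\in\ker A$, the vector field $X_u=\frac12\nabla u$ is real holomorphic and $\mathcal L_{X_u}\om=\ddbar u$. Thus $\gamma_u=\exp X_u$ is an automorphism, and
\[
\gamma_u^*\om=\om_{\Psi(u)},\qquad \Psi(u):=\int_0^1u\circ\exp(tX_u)\,dt .
\]
The space $\ker A$ has finite dimension, and all the norms $|\cdot|_r$ agree on it; we write $|u|$. The map $\Psi$ is smooth into every $H^r$. It satisfies $\Psi(u)=u+O(|u|^2)$ and $N(\Psi(u))=0$.

\begin{prop}\label{PropStab}
Given $s$ and $\bar\tau$, there are $\eps,C>0$ with the following property. If $\tau\le\bar\tau$ and $\vp_0\in\calH_\om$ satisfies $|\vp_0|_s\le\eps$, then there is $u\in\ker A$ with
\begin{equation}\label{stab}
|u|\le C|\vp_0|_s,\qquad |\vp_k-\Psi(u)|_s\le C|\vp_0|_s(1+\tau\lambda)^{-k}\quad\text{for all }k\ge0.
\end{equation}
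In particular $|\vp_k|_s\le C'|\vp_0|_s$ for all $k$, with $C'$ independent of $\tau$.
\end{prop}

\begin{proof}
No constant in this proof depends on $\tau$ or $k$. Let $\Pi$ be the spectral projection onto $\ker A$. Since $\Pi\Psi$ is a local diffeomorphism of $\ker A$ at $0$, we can define $\Gamma=\Psi\circ(\Pi\Psi)^{-1}$ on a small closed ball. Then $\Pi\Gamma(a)=a$ and $N(\Gamma(a))=0$. As long as $|\vp_k|_s$ is small, write
\[
\vp_k=\Gamma(a_k)+y_k,\qquad a_k=\Pi\vp_k,\qquad \sigma_k=|a_k|+|y_k|_s .
\]
Then $\Pi y_k=0$, and $\sigma_k$ is comparable to $|\vp_k|_s$.

\medskip\noindent\emph{One step.} Suppose $\sigma_{k-1}$ and $\sigma_k$ are small. Expand $N$ at $\Gamma(a_k)$. Lemma \ref{LemEst}, with $K$ the image of $\Gamma$, gives $N(\vp_k)=-Ay_k+q_k$, where
\[
|q_k|_{s-2}\le C\sigma_k|y_k|_s,\qquad |q_k|_{s-1}\le C\sigma_k|y_k|_{s+1}.
\]
Applying $\Pi$ to \eqref{RIpot} gives $a_k-a_{k-1}=\tau\Pi q_k$, so
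\begin{equation}\label{drift}
|a_k-a_{k-1}|\le C\tau\sigma_k|y_k|_s .
\end{equation}
Equation \eqref{RIpot} also gives
\[
(1+\tau A)y_k=y_{k-1}+\tau q_k-\big(\Gamma(a_k)-\Gamma(a_{k-1})\big).
\]
Pair this with $y_k$, and use \eqref{adapted} and \eqref{drift}:
\[
|y_k|_s^2+\tau(Ay_k,y_k)_s\le|y_{k-1}|_s|y_k|_s+C\tau\sigma_k|y_k|_{s+1}^2 .
\]
Since $\Pi y_k=0$, we have $\lambda|y_k|_s^2\le(Ay_k,y_k)_s$, and so $|y_k|_{s+1}^2\le(1+\lambda^{-1})(Ay_k,y_k)_s$. Hence there is $C_1$ such that, provided $C_1\sigma_k\le\frac12$,
\begin{equation}\label{contract}
\big(1+\tau\lambda(1-C_1\sigma_k)\big)|y_k|_s\le|y_{k-1}|_s .
\end{equation}

\medskip\noindent\emph{Convergence.} We claim that $\sigma_k\le2\sigma_0$ for all $k$ if $\eps$ is small. Assume this for all indices less than $k$. By Proposition \ref{PropStep}(ii), $\vp_k$ exists and $\sigma_k\le C\sigma_0$. So \eqref{drift} and \eqref{contract} hold up to the index $k$, and
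\[
|y_j|_s\le(1+\tau\lambda/2)^{-j}|y_0|_s,\qquad j\le k .
\]
As $\sum_{j\ge1}\tau(1+\tau\lambda/2)^{-j}=2/\lambda$, summing \eqref{drift} gives $|a_k-a_0|\le C\sigma_0|y_0|_s\le|y_0|_s$. Therefore $\sigma_k\le|a_0|+2|y_0|_s\le2\sigma_0$, which proves the claim.

The same summation, started at the index $k$, shows that $a_k$ has a limit $a_\infty$ and that
\begin{equation}\label{tail}
|a_k-a_\infty|\le C|y_k|_s .
\end{equation}
Thus $\vp_k$ converges in $H^s$ to $\Gamma(a_\infty)=\Psi(u)$ for some $u\in\ker A$ with $|u|\le C|\vp_0|_s$.

\medskip\noindent\emph{The rate.} The forms $\gamma_{-u}^*\om_k$ are again an iteration, with potentials
\begin{equation}\label{recentre}
\tilde\vp_k=(\vp_k-\Psi(u))\circ\gamma_{-u}.
\end{equation}
Composition with $\gamma_{\pm u}$ is uniformly bounded on $H^s$, so $|\tilde\vp_0|_s\le C|\vp_0|_s$. After decreasing $\eps$, everything above applies to $\tilde\vp_k$, and now $\tilde a_\infty=0$. By \eqref{tail},
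\[
\tilde\sigma_k\le C|\tilde y_k|_s\le C|\vp_0|_s(1+\tau\lambda/2)^{-k},
\]
so $\sum_{k\ge1}\tau\tilde\sigma_k\le C$. Inequality \eqref{contract} implies
\[
(1+\tau\lambda)|\tilde y_k|_s\le(1+C_1\lambda\tau\tilde\sigma_k)|\tilde y_{k-1}|_s ,
\]
and the product of the factors on the right is bounded. Hence $|\tilde\vp_k|_s\le C|\tilde y_k|_s\le C|\vp_0|_s(1+\tau\lambda)^{-k}$. Composing with $\gamma_u$ gives \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmC}]
By \cite[Theorem 1.6]{Zh}, the iteration exists for all $k$, and there are automorphisms $h_k$ in the identity component such that $h_k^*\om_k$ converges smoothly to a cscK form. (In the Fano case with $\tau\le1$ this is the main theorem of \cite{DR}.) Take this limit as the reference form $\om$.

Given $s$, choose a single index $l$ such that the potential of $h_l^*\om_l$ has $|\cdot|_s$ norm at most $\eps$. Apply Proposition \ref{PropStab}, with $\bar\tau=\tau$, to the iteration $\{h_l^*\om_{l+j}\}_{j\ge0}$. Pulling back by the fixed map $h_l^{-1}$, we see that the potentials of $\om_k$ converge in $H^s$ to a cscK potential, with error $O((1+\tau\lambda)^{-k})$. Since $s$ is arbitrary, Sobolev embedding gives \eqref{rate}.

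For the lower bound, take $v$ with $Av=\lambda v$ and $\|v\|_1=1$, and let $\vp_0=\theta v$ with $\theta>0$ small. With $\tilde\vp_k$ as in \eqref{recentre}, put $b_k=\langle\tilde\vp_k,v\rangle_1$. Since $|u|\le C\theta$, we have $\tilde\vp_0=\theta v-u+O(\theta^2)$. As $u$ is orthogonal to $v$, this gives $b_0=\theta+O(\theta^2)$. By \eqref{RIpot}, \eqref{lip} and \eqref{stab},
\[
(1+\tau\lambda)b_k-b_{k-1}=\tau\langle Q_0(\tilde\vp_k),v\rangle_1=O\big(\tau\theta^2(1+\tau\lambda)^{-2k}\big).
\]
Multiply by $(1+\tau\lambda)^{k-1}$ and sum. We get $(1+\tau\lambda)^kb_k=\theta+O(\theta^2)$, uniformly in $k$. Finally, $|b_k|\le C\|\Delta_\om\tilde\vp_k\|_{C^0}\le C\|\om_k-\om_\infty^\tau\|_{C^0}$.
\end{proof}

\section{Estimates independent of the time step}

Let $\psi(t)$ be the potential of the flow, so that $\dot\psi=N(\psi)$ and $\psi(0)=\vp_0$. Put $\psi_k=\psi(k\tau)$ and $e_k=\vp_k-\psi_k$. Taylor's formula gives
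\[
\psi_{k-1}=\psi_k-\tau N(\psi_k)+\tau r_k,\qquad r_k:=\frac1\tau\int_{(k-1)\tau}^{k\tau}\big(t-(k-1)\tau\big)\ddot\psi(t)\,dt .
\]
Subtracting this from \eqref{RIpot}, we obtain
\begin{equation}\label{erroreq}
e_k-\tau\big(N(\psi_k+e_k)-N(\psi_k)\big)=e_{k-1}+\tau r_k .
\end{equation}
The right side is the function $h$ of Proposition \ref{PropStep} for $\psi=\psi_k$. We first compare the iteration with the flow on bounded intervals.

\begin{prop}\label{PropFinite}
For $T<T_{\max}$ and any $s$ there are $C,\tau_0>0$ such that $\vp_k$ exists and $\|e_k\|_s\le C\tau$ whenever $\tau\le\tau_0$ and $k\tau\le T$.
\end{prop}

\begin{proof}
Take $K=\psi([0,T])$, and note that $\|r_k\|_s\le C\tau$. Suppose that $\vp_j$ exists and $\|e_j\|_s\le\tau^{1/2}$ for $j<k$. By Proposition \ref{PropStep}(i), $\vp_k$ exists and $\|e_k\|_s\le C\tau^{1/2}$. For small $\tau$ and $j\le k$, inequalities \eqref{tame} and \eqref{garding} give
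\[
\langle N(\psi_j+e_j)-N(\psi_j),e_j\rangle_s\le(-c+C\tau^{1/2})\|e_j\|_{s+1}^2+C\|e_j\|_s^2\le C\|e_j\|_s^2 .
\]
Pairing \eqref{erroreq} with $e_j$ therefore yields
\[
(1-C\tau)\|e_j\|_s\le\|e_{j-1}\|_s+C\tau^2 .
\]
Since $e_0=0$, it follows that $\|e_k\|_s\le CTe^{2CT}\tau$. This is at most $\tau^{1/2}$ when $\tau$ is small, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmD}]
The first assertion is Proposition \ref{PropFinite}. Assume (a), and take the cscK limit of $\om(t_j)$ as the reference form $\om$. The iteration then exists for all $k$ and $\tau$ by \cite{Zh}. Fix $s$.

\medskip\noindent\emph{Step 1: proof of \eqref{rate} and (b).}
Let $\eps$ be given by Proposition \ref{PropStab} with $\bar\tau=1$. We may assume it is so small that $\om_k\ge\om/2$ along any iteration to which that proposition applies. Choose $T$ with $|\psi(T)|_s<\eps/2$, and put $k_0=\lceil T/\tau\rceil$. By Proposition \ref{PropFinite} there is $\tau_0$ such that, for $\tau\le\tau_0$, the potentials $\vp_0,\dots,\vp_{k_0}$ lie within $C\tau$ of $\psi([0,T+1])$ in $H^s$, and $|\vp_{k_0}|_s\le\eps$. Apply Proposition \ref{PropStab} from the index $k_0$ on. As $(1+\tau\lambda)^{k_0}\le e^{\lambda(T+1)}$, we obtain
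\begin{equation}\label{unif}
\|\vp_k^\tau-\vp_\infty^\tau\|_s\le C(1+\tau\lambda)^{-k},\qquad \|\vp_k^\tau\|_s\le C,\qquad \om_k^\tau\ge C^{-1}\om
\end{equation}
for all $k\ge0$ and $\tau\le\tau_0$.

Now let $\tau_*\in[\tau_0,1]$. By Theorem \ref{ThmC}, some $\om_l^{\tau_*}$ lies in the interior of the neighborhood of $\om_\infty^{\tau_*}$ provided by Proposition \ref{PropStab}. By Lemma \ref{LemCont}, so does $\om_l^\tau$ for $\tau$ close to $\tau_*$, and the first $l$ iterates vary continuously. Hence \eqref{unif} holds uniformly near $\tau_*$. By compactness of $[\tau_0,1]$, it holds for all $\tau\in(0,1]$. Since $s$ is arbitrary, this proves \eqref{rate} and (b).

\medskip\noindent\emph{Step 2: decay of the flow.}
Let $t<t'$. Apply \eqref{unif} at the indices $\lfloor t/\tau\rfloor$ and $\lfloor t'/\tau\rfloor$, and let $\tau\to0$. By Proposition \ref{PropFinite} we get $\|\psi(t)-\psi(t')\|_s\le Ce^{-\lambda t}$. Taking $t'=t_j\to\infty$ gives $\|\psi(t)\|_s\le C_se^{-\lambda t}$ for every $s$. In particular $K=\psi([0,\infty))\cup\{0\}$ is compact. Since $\ddot\psi=L_\psi N(\psi)$ and $N(0)=0$, we also have
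\begin{equation}\label{rk}
|r_k|_s\le C\tau e^{-\lambda k\tau},\qquad\text{so that}\qquad \sum_{k\ge1}\tau|r_k|_s\le C\tau .
\end{equation}

\medskip\noindent\emph{Step 3: proof of \eqref{error}.}
By \eqref{unif} it suffices to consider small $\tau$. When $|e_k|_s$ is small, \eqref{tame}, \eqref{vary} and \eqref{adapted} give
\[
\big(N(\psi_k+e_k)-N(\psi_k),e_k\big)_s\le-(Ae_k,e_k)_s+\beta_k|e_k|_{s+1}^2,
\]
where $\beta_k=C_2(e^{-\lambda k\tau}+|e_k|_s)$. If $\beta_k\le1$, the right side is at most $\beta_k|e_k|_s^2$ by \eqref{adapted}. Then \eqref{erroreq} implies
\begin{equation}\label{gron}
(1-\tau\beta_k)|e_k|_s\le|e_{k-1}|_s+\tau|r_k|_s .
\end{equation}
Fix $T$ with $C_2e^{-\lambda T}\le\frac12$, and put
\[
k_0=\lceil T/\tau\rceil,\qquad k_1=\big\lceil(\lambda\tau)^{-1}\log(1/\tau)\big\rceil .
\]
For $k\le k_0$, Proposition \ref{PropFinite} gives $|e_k|_s\le C\tau$.

Let $k_0<k\le k_1$, and suppose $|e_j|_s\le\tau^{1/2}$ for $j<k$. Proposition \ref{PropStep}(i) gives $|e_k|_s\le C\tau^{1/2}$. Hence \eqref{gron} holds for all indices in $(k_0,k]$, and
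\[
\sum_{k_0<j\le k}\tau\beta_j\le C+C\tau^{1/2}\log(1/\tau)\le C_3 .
\]
Iterating \eqref{gron} and using \eqref{rk}, we find
\[
|e_k|_s\le e^{2C_3}\Big(|e_{k_0}|_s+\sum_j\tau|r_j|_s\Big)\le C\tau\le\tau^{1/2}.
\]
By induction, $|e_k|_s\le C\tau$ for all $k\le k_1$.

For $k\ge k_1$, Step 2 gives $|\psi_k|_s\le C\tau$. In particular $|\vp_{k_1}|_s\le C\tau$, and Proposition \ref{PropStab} gives $|\vp_k|_s\le C\tau$ for all $k\ge k_1$. So $|e_k|_s\le C\tau$ in this range too.

\medskip\noindent\emph{Step 4: proof of \eqref{exact}.}
Suppose \eqref{exact} fails. Then $\sup_k\|e_k\|_2=o(\tau)$ along a sequence $\tau\to0$. By \eqref{Lformula}, \eqref{lip} and Step 3,
\[
\|N(\vp_j)-N(\psi_j)\|_{L^2/\RR}\le C\|e_j\|_2+C\|e_j\|_s^2=o(\tau),
\]
uniformly in $j$. Fix $t>0$, sum \eqref{erroreq} over the indices $j\le t/\tau$, and divide by $\tau$. This shows that $\sum_{j\le t/\tau}r_j\to0$ in $L^2/\RR$. But $r_j=\frac\tau2\ddot\psi(j\tau)+O(\tau^2)$, so the same sum tends to $\frac12(\dot\psi(t)-\dot\psi(0))$. Thus $\dot\psi$ is constant in $t$. It tends to $0$ by Step 2, so $N(\vp_0)=0$ and $\om_0$ is cscK.

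\medskip\noindent\emph{Step 5: (b) implies (a).}
Assume (b). By Proposition \ref{PropFinite}, the flow stays in a compact subset of $\calH$. The flow extends as long as its Ricci curvature is bounded \cite[Theorem 1.2]{CZ}, so $T_{\max}=\infty$. The Mabuchi energy is bounded on compact sets, and its derivative along the flow is a negative multiple of $\int_M|\nabla f_{\om(t)}|^2\om(t)^n$. Hence this integral tends to $0$ along some sequence $t_j\to\infty$. A subsequence of $\om(t_j)$ then converges to a cscK form.
\end{proof}

\section{Metric convergence in the semistable case}\label{SecGH}

Let $M$ be Fano, let $\calH$ be the space of K\"ahler forms in $c_1(M)$, and let $V$ be their volume. Fix $\tau\in(0,1]$. We use the following formula for the Mabuchi energy $E$ (see \cite[\S2]{DR}). For any $\eta\in\calH$ and $\eta_\vp=\eta+\ddbar\vp>0$,
\begin{equation}\label{Mabuchi}
E(\eta_\vp)-E(\eta)=\frac1V\int_M\log\frac{\eta_\vp^n}{\eta^n}\,\eta_\vp^n+\frac1V\int_Mf_\eta(\eta^n-\eta_\vp^n)-\AM(\vp)+\frac1V\int_M\vp\,\eta_\vp^n .
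\end{equation}
Here the Aubin--Mabuchi functional, based at $\eta$, satisfies
\[
\frac1V\int_M\vp\,\eta_\vp^n\le\AM(\vp)\le\frac1V\int_M\vp\,\eta^n .
\]
That $E$ decreases along the iteration goes back to \cite{R08}. We keep track of the entropy term in the decrease.

\begin{prop}\label{PropL1}
If $E$ is bounded below, then $\int_M|\Ric\om_k-\om_k|_{\om_k}\om_k^n\to0$.
\end{prop}

\begin{proof}
Apply \eqref{Mabuchi} with $\eta=\om_k$ and $\vp=\tau f_{\om_k}$, so that $\eta_\vp=\om_{k-1}$. Put $I=V^{-1}\int_M\vp(\om_k^n-\om_{k-1}^n)\ge0$ and $\rho_k=\om_{k-1}^n/\om_k^n$. The second term in \eqref{Mabuchi} equals $I/\tau$, and the last two add up to at least $-I$. Since $\tau\le1$,
\[
E(\om_{k-1})-E(\om_k)\ge\frac1V\int_M\rho_k\log\rho_k\,\om_k^n\ge\frac12\Big(\frac1V\int_M|\rho_k-1|\,\om_k^n\Big)^2,
\]
where the last step is Pinsker's inequality. Hence $\int_M|\rho_k-1|\,\om_k^n\to0$.

For $x\in[0,\infty)^n$ put
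\[
\Theta(x)=\frac1n\sum x_i-\Big(\prod x_i\Big)^{1/n}+\Big|\prod x_i-1\Big| .
\]
This function is continuous and nonnegative, and it vanishes only at $(1,\dots,1)$. It also satisfies $\Theta(x)\ge\frac1n\sum x_i-1$. So for each $\eps>0$ there is $C_\eps$ with $\sum|x_i-1|\le\eps+C_\eps\Theta(x)$.

Let $x_i$ be the eigenvalues of $\om_{k-1}$ with respect to $\om_k$. Then $\prod x_i=\rho_k$ and $\int_M\sum x_i\,\om_k^n=nV$. Therefore
\[
\int_M\Theta(x)\,\om_k^n=\int_M\big(1-\rho_k^{1/n}+|\rho_k-1|\big)\,\om_k^n\le2\int_M|\rho_k-1|\,\om_k^n\to0 .
\]
It follows that $\int_M\sum|x_i-1|\,\om_k^n\to0$. By \eqref{RItau}, the eigenvalues of $\Ric\om_k-\om_k$ are $(x_i-1)/\tau$, so the proof is complete.
\end{proof}

We use the following compactness theorem. The structure of the metric limit is due to Tian and Wang \cite{TW}. The algebraic structure is due to Jiang, Wang and Zhu \cite[Theorem 1.3, Corollary 1.4 and \S8]{JWZ}; see also \cite[Proposition 3.8]{BBEGZ}.

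\begin{theorem}\label{ThmAlmost}
Let $n\ge2$ and $\eta_j\in\calH$, and let $\eta_j(t)$ be the K\"ahler--Ricci flow starting at $\eta_j$. Suppose that $\Ric\eta_j\ge-C\eta_j$, that $\operatorname{diam}(M,\eta_j)\le C$, and that
\[
\int_M|\Ric\eta_j-\eta_j|_{\eta_j}\eta_j^n\to0,\qquad \int_0^1\!\!\int_M|R_{\eta_j(t)}-n|\,\eta_j(t)^n\,dt\to0 .
\]
Then, along a subsequence, suitable embeddings of $M$ by a fixed system $|-lK_M|$ converge in the Hilbert scheme to a $\mathbb Q$-Fano variety $W$ with a weak K\"ahler--Einstein metric. Moreover, $(M,\eta_j)$ converges in the Gromov--Hausdorff sense to the metric completion of the regular part of $W$.
\end{theorem}

\begin{lemma}\label{LemAlmost}
Let $\eta_j$ be a subsequence of the iteration along which $\int_M|\Ric\eta_j-\eta_j|_{\eta_j}\eta_j^n\to0$. Then the other hypotheses of Theorem \ref{ThmAlmost} on $\eta_j$ hold as well.
\end{lemma}

\begin{proof}
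By \eqref{RItau}, $\Ric\eta_j-\eta_j\ge-\eta_j/\tau$. So the negative part of $\Ric\eta_j-\eta_j$ is uniformly bounded, and it tends to $0$ in every $L^p$ with $p<\infty$. Aubry's extension of Myers' theorem \cite{Au} states that a closed manifold $(M,g)$ of real dimension $2n$ has diameter at most $C(n,p)$ if, for some $p>n$, the volume-normalized $L^p$ norm of the negative part of $\Ric g-g$ is less than $\eps(n,p)$. This gives the diameter bound.

Along the flow $\eta_j(t)$, the function $\zeta=R-n$ has mean zero and satisfies
\[
\partial_t\zeta=\Delta\zeta+\zeta+|\Ric\eta_j(t)-\eta_j(t)|^2,\qquad \partial_t\,\eta_j(t)^n=-\zeta\,\eta_j(t)^n .
\]
Let $w$ solve $\partial_tw=\Delta w+w$ with $w(0)=\max(-\zeta(0),0)$. By the maximum principle, $-\zeta\le w$ and $0\le w\le ne^t/\tau$. Hence, for $t\le1$,
\[
\frac d{dt}\int_Mw\,\eta_j(t)^n=\int_Mw(1-\zeta)\,\eta_j(t)^n\le(1+ne/\tau)\int_Mw\,\eta_j(t)^n .
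\]
Since $\int_Mw(0)\,\eta_j^n\to0$, we conclude that $\int_M|\zeta|\,\eta_j(t)^n\le2\int_Mw\,\eta_j(t)^n\to0$, uniformly for $t\in[0,1]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmE}]
For $n=1$ the result follows from Theorem \ref{ThmC}, so let $n\ge2$. Consider any subsequence as in Lemma \ref{LemAlmost}, and let $W$ be a limit given by Theorem \ref{ThmAlmost}. As $W$ is K\"ahler--Einstein, it is K-polystable \cite{Be16}.

The variety $W$ lies in the closure of the orbit of $M$ under the projective linear group. So it is the central fiber of a flat family over a smooth pointed curve that is the trivial family with fiber $M$ away from the marked point. The total space is normal, and the central fiber is an irreducible principal divisor after shrinking the curve. The relative divisor $-lK$ is linearly equivalent to $\mathcal O(1)$ off this fiber, and therefore everywhere. Thus the family is $\mathbb Q$-Gorenstein. K-semistability is open in such families \cite{BLX}, so $M$ is K-semistable. If $M$ is not K-semistable, no such subsequence exists and no iterate is K\"ahler--Einstein. This proves (ii).

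Now let $M$ be K-semistable. Then $E$ is bounded below \cite{Li}, so by Proposition \ref{PropL1} the previous paragraphs apply to every subsequence. Two $\mathbb Q$-Gorenstein families of Fano varieties over a pointed curve, isomorphic away from the marked point and with K-polystable central fibers, have isomorphic central fibers \cite[Theorem 1.1]{BX}. Compare our family with a base change of the special degeneration of $M$ to $M_\infty$. This gives $W\cong M_\infty$. The weak K\"ahler--Einstein metric of $M_\infty$ is unique up to automorphisms \cite[\S5]{BBEGZ}. So all subsequential limits are isometric, and the whole sequence converges.
\end{proof}

Two questions remain. First, we do not prove that \eqref{rate} is uniform in $\tau$ in every class containing a cscK metric. By Theorem \ref{ThmD}, condition (b) in such a class is equivalent to global existence and convergence of the pseudo-Calabi flow. To our knowledge this is open; see \cite{CZ,CT} for partial results. In the Fano case our proof uses the convergence of the flow and does not reprove it. Second, on a K-unstable Fano manifold we obtain the scaling limit on bounded time intervals, but we do not determine the behavior as $k\to\infty$ for fixed $\tau$.

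\begin{thebibliography}{99}
\small

\bibitem{Au} E. Aubry, Finiteness of $\pi_1$ and geometric inequalities in almost positive Ricci curvature, Ann. Sci. \'Ecole Norm. Sup. 40 (2007), 675--695.

\bibitem{Be13} R.J. Berman, Relative K\"ahler--Ricci flows and their quantization, Anal. PDE 6 (2013), 131--180.

\bibitem{Be16} R.J. Berman, K-polystability of $\mathbb Q$-Fano varieties admitting K\"ahler--Einstein metrics, Invent. Math. 203 (2016), 973--1025.

\bibitem{BB} R.J. Berman, B. Berndtsson, Convexity of the K-energy on the space of K\"ahler metrics and uniqueness of extremal metrics, J. Amer. Math. Soc. 30 (2017), 1165--1196.

\bibitem{BBEGZ} R.J. Berman, S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, K\"ahler--Einstein metrics and the K\"ahler--Ricci flow on log Fano varieties, J. Reine Angew. Math. 751 (2019), 27--89.

\bibitem{BLX} H. Blum, Y. Liu, C. Xu, Openness of K-semistability for Fano varieties, Duke Math. J. 171 (2022), 2753--2797.

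\bibitem{BX} H. Blum, C. Xu, Uniqueness of K-polystable degenerations of Fano varieties, Ann. of Math. 190 (2019), 609--656.

\bibitem{Cao} H.-D. Cao, Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds, Invent. Math. 81 (1985), 359--372.

\bibitem{CSW} X.X. Chen, S. Sun, B. Wang, K\"ahler--Ricci flow, K\"ahler--Einstein metric, and K-stability, Geom. Topol. 22 (2018), 3145--3173.

\bibitem{CZ} X.X. Chen, K. Zheng, The pseudo-Calabi flow, J. Reine Angew. Math. 674 (2013), 195--251; arXiv:1004.2663.

\bibitem{CT} J. Cheng, J. Tian, An improvement of regularity result for pseudo Calabi flow, arXiv:2603.19405.

\bibitem{DR} T. Darvas, Y.A. Rubinstein, Convergence of the K\"ahler--Ricci iteration, Anal. PDE 12 (2019), 721--735; arXiv:1705.06253.

\bibitem{GOPT} C. Gonz\'alez, A. Ostermann, C. Palencia, M. Thalhammer, Backward Euler discretization of fully nonlinear parabolic problems, Math. Comp. 71 (2002), 125--145.

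\bibitem{GPS} B. Guo, D.H. Phong, J. Sturm, On the K\"ahler--Ricci flow on Fano manifolds, arXiv:2001.06329.

\bibitem{Ha} Y. Hashimoto, Existence of twisted constant scalar curvature K\"ahler metrics with a large twist, Math. Z. 292 (2019), 791--803; arXiv:1508.00513.

\bibitem{JWZ} W. Jiang, F. Wang, X. Zhu, Bergman kernels for a sequence of almost K\"ahler--Ricci solitons, Ann. Inst. Fourier 67 (2017), 1279--1320; numbering as in arXiv:1401.6542.

\bibitem{Li} C. Li, Yau--Tian--Donaldson correspondence for K-semistable Fano manifolds, J. Reine Angew. Math. 733 (2017), 55--85.

\bibitem{LWX} C. Li, X. Wang, C. Xu, Algebraicity of the metric tangent cones and equivariant K-stability, J. Amer. Math. Soc. 34 (2021), 1175--1214.

\bibitem{PSZ} J. Pr\"uss, G. Simonett, R. Zacher, On convergence of solutions to equilibria for quasilinear parabolic problems, J. Differential Equations 246 (2009), 3902--3931.

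\bibitem{R07} Y.A. Rubinstein, The Ricci iteration and its applications, C. R. Math. Acad. Sci. Paris 345 (2007), 445--448.

\bibitem{R08} Y.A. Rubinstein, Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics, Adv. Math. 218 (2008), 1526--1565.

\bibitem{Ta} M.E. Taylor, Partial Differential Equations III: Nonlinear Equations, 2nd ed., Springer, 2011.

\bibitem{TW} G. Tian, B. Wang, On the structure of almost Einstein manifolds, J. Amer. Math. Soc. 28 (2015), 1169--1209.

\bibitem{TZ} G. Tian, X. Zhu, Convergence of the K\"ahler--Ricci flow on Fano manifolds, J. Reine Angew. Math. 678 (2013), 223--245.

\bibitem{Zh} K. Zhang, The Ricci iteration towards cscK metrics, arXiv:2311.15524.

\end{thebibliography}

\end{document}
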